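\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{Thm}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Prop}{Proposition}
\newcommand{\R}{\mathbf{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}\par\nopagebreak\smallskip}
\newcommand{\step}[2]{\par\medskip\noindent{\bf step #1} #2\par\nopagebreak\smallskip}

\title{Sharp lower bound on the critical norm for $L^2$ super critical
nonlinear Schr\"odinger equations without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation $iu_t=-\Delta u-|u|^{p-1}u$ on $\R^N$, $N\geq1$, in the
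whole range $0<s_c=\frac N2-\frac2{p-1}<1$. Let $p_c=\frac N2(p-1)$. We prove that
every $H^1$ solution which blows up at a finite time $T$ satisfies
$$|u(t)|_{L^{p_c}}\geq c\,|\log(T-t)|^{\frac1{p_c}},\qquad
|u(t)|_{\dot H^{s_c}}\geq c\,|\log(T-t)|^{\frac12}$$
near $T$, with $c=c(N,p)>0$. For $N\geq 3$ the data may be taken in
$\dot H^{s_c}\cap\dot H^1$. This removes the radial assumption from a theorem of
Merle and Rapha\"el, and the two exponents are attained by the known self similar
blow up solutions, in particular when $N=p=3$. The proof also gives finite time
blow up for all nonzero data of nonpositive energy in the same range.
\end{abstract}

\section{Introduction}

\subsection{Setting of the problem}

This paper deals with the focusing equation
\begin{equation}\label{nls}
iu_t=-\Delta u-|u|^{p-1}u,\qquad u(0)=u_0,\qquad x\in\R^N,
\end{equation}
under the standing assumptions
$$N\geq1,\qquad p>1,\qquad 0<s_c=\frac N2-\frac2{p-1}<1 .$$
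The scaling $u\mapsto R^{\frac2{p-1}}u(R^2t,Rx)$ preserves the norm of
$\dot H^{s_c}$ and those of the Lorentz spaces $L^{p_c,q}$, where
$p_c=\frac N2(p-1)$. We have $2<p_c<p+1$ and
$$\dot H^{s_c}\subset L^{p_c,2}\subset L^{p_c,p_c}=L^{p_c},\qquad
\dot H^{s_c}\cap\dot H^1\subset L^{p+1}.$$

We use the following facts from the Cauchy theory, see \cite{GV,CW,C} and
\cite[Section 1.1]{MR}. Assume that
\begin{equation}\label{data}
u_0\in H^1,\qquad\mbox{or}\qquad N\geq3\ \mbox{ and }\ u_0\in\dot H^{s_c}\cap\dot H^1 .
\end{equation}
Then \eqref{nls} has a maximal solution
$u\in\mathcal C([0,T),\dot H^{s_c}\cap\dot H^1)$. If $T<+\infty$, then for $t$ near $T$,
\begin{equation}\label{scal}
|\nabla u(t)|_{L^2}\geq c(u_0)\,(T-t)^{-\frac{1-s_c}2},\qquad c(u_0)>0 .
\end{equation}
The energy $E(u)=\frac12\int|\nabla u|^2-\frac1{p+1}\int|u|^{p+1}$ is constant.
Finally, with
$$\rho=|u|^2,\qquad j=2\im(\bar u\nabla u),\qquad
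K=4\re(\nabla\bar u\otimes\nabla u),\qquad \gamma_p=\frac{2(p-1)}{p+1},$$
the local conservation laws of mass and momentum hold in the sense of distributions:
\begin{equation}\label{laws}
\partial_t\rho+\dv j=0,\qquad
\partial_tj+\dv K=\nabla\Delta\rho+\gamma_p\nabla|u|^{p+1}.
\end{equation}
From now on, a \emph{solution} is a solution of \eqref{nls} which is continuous
with values in $\dot H^{s_c}\cap\dot H^1$, has constant energy and satisfies
\eqref{laws}.

\medskip
The Cauchy theory gives no lower bound like \eqref{scal} for a scaling invariant
norm. Merle and Rapha\"el \cite{MR} proved that \emph{radial} blow up solutions satisfy
\begin{equation}\label{MRbound}
|u(t)|_{L^{p_c}}\geq|\log(T-t)|^{\gamma}\quad\mbox{for some }\gamma=\gamma(N,p)>0
\end{equation}
when $N\geq3$, or $N=2$ and $p<5$. Their exponent for $N=p=3$ is $\frac1{12}$, and
they left the sharp value open. Solutions whose critical norm grows only
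logarithmically were then constructed in \cite{MRS} for small $s_c$. Li \cite{Li}
computed the exact rate for solutions converging to a self similar profile: it is
$|\log(T-t)|^{1/p_c}$. We show that no blow up solution, radial or not, has a
slower rate.

\subsection{The strategy: a quantitative Liouville theorem}

As in \cite{MR}, we run the flow backwards from a time $t$ close to $T$. In the
units given by $|\nabla u(t)|_{L^2}$, this yields a solution of negligible energy
with a very long life. The next result says that the critical norm of its data
must then be large.

\begin{Thm}[Life span of solutions with small energy]\label{thm1}
Let $N\geq1$, $0<s_c<1$ and $1\leq q<+\infty$. There exist
$\delta_0=\delta_0(N,p)>0$ and $C=C(N,p,q)$ with the following property. If $v$ is
a solution on $[0,\tau]$ with $v(0)\neq0$ and
\begin{equation}\label{energy}
\forall t\in[0,\tau],\qquad E(v)\leq\delta_0|\nabla v(t)|_{L^2}^2,
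\end{equation}
then
\begin{equation}\label{life}
\tau\,|\nabla v(0)|_{L^2}^{\frac2{1-s_c}}\leq C\exp\left(C|v(0)|_{L^{p_c,q}}^q\right).
\end{equation}
In particular, if $u_0\neq0$ satisfies \eqref{data} and $E(u_0)\leq0$, then the
solution blows up in finite time, in both time directions.
\end{Thm}

\head{Comments on Theorem \ref{thm1}}

{\it 1. Earlier blow up results}: Negative energy has long been known to force
blow up for data of finite variance \cite{G}, and for radial $H^1$ data when
$N\geq2$ and $p\leq5$ \cite{OT}. Radial data in $\dot H^{s_c}\cap\dot H^1$ are
treated in \cite{MR}. For general $H^1$ data, the results of \cite{HR,DWZ} leave
open the possibility of growth in infinite time. This was recently excluded by
Yang \cite{Y} for $N=p=3$, and by Liu and Yang \cite{LY} for $N\geq2$ and
$0<s_c\leq\frac12$. These two papers also cover positive energies below the ground
state threshold, which we do not consider. Their bound on the life span is a power
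of the total mass, which gives no information on the critical norm near a blow up
time. Their method is limited to $s_c\leq\frac12$, see \cite[Remark 3.3]{LY}.

\medskip
{\it 2. On the proof}: As in \cite{Y,LY}, we use a virial quantity
$G=\int a\cdot j$ in which the vector field $a$ depends on $\rho(t)$, and we prove
$G'\lesssim-|\nabla v|_{L^2}^2$ and $|G|\lesssim|\nabla v|_{L^2}$. When the local
mass is small, the potential energy lives on a set of dimension at most $2s_c$. It
is then enough to have $\sym\nabla a\leq I$ everywhere and $\dv a>N-2s_c$ on this
set. For $s_c\neq\frac12$ we build such a field scale by scale from a matrix
logistic equation. For $s_c>\frac12$ it expands in only $N-1$ directions. The
terms due to $\partial_ta$ are small by orthogonality between scales. The gain
from $N-2s_c$ to the next integer is in the spirit of the rank constraints on
concentrating divergence free tensors \cite{Bo,DR,GR}, although we use no result
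from these works. For $s_c=\frac12$ this construction degenerates, and we localize
the one dimensional multiplier of Yang \cite{Y} instead.

\subsection{The sharp rate for the critical norms}

Our main result is the following.

\begin{Thm}[Sharp lower bound for the critical norms]\label{thm2}
Let $N\geq1$, $0<s_c<1$ and $1\leq q<+\infty$. There exists $c=c(N,p,q)>0$ with
the following property. If $u_0$ satisfies \eqref{data} and the solution blows up
at $0<T<+\infty$, then for all $t$ close enough to $T$,
\begin{equation}\label{main}
|u(t)|_{L^{p_c,q}}\geq c\,|\log(T-t)|^{\frac1q}.
\end{equation}
In particular, with $c=c(N,p)>0$,
\begin{equation}\label{main2}
|u(t)|_{L^{p_c}}\geq c\,|\log(T-t)|^{\frac1{p_c}},\qquad
|u(t)|_{\dot H^{s_c}}\geq c\,|\log(T-t)|^{\frac12}.
\end{equation}
\end{Thm}

\head{Comments on Theorem \ref{thm2}}

{\it 1. Comparison with \eqref{MRbound}}: No symmetry is assumed, and the cases
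$N=1$ and $N=2$, $p\geq5$ left open in \cite{MR} are included. For $N=p=3$, the
exponent $\frac1{12}$ becomes $\frac13$ in $L^3$ and $\frac12$ in $\dot H^{1/2}$.
To our knowledge, even the unboundedness of the critical norm was open for general
nonradial blow up solutions.

\medskip
{\it 2. Optimality of the exponents}: Suppose that \eqref{nls} has a smooth
nonvanishing radial self similar profile with the decay $|x|^{-2/(p-1)}$, in the
precise sense of \cite{Li}. Then \cite[Theorem 1.5]{Li} provides $H^1$ blow up
solutions for which the two norms in \eqref{main2} are comparable to
$|\log(T-t)|^{1/p_c}$ and $|\log(T-t)|^{1/2}$. Such profiles exist for small $s_c$
in every dimension \cite{BMR} and for $N=p=3$ \cite{DS}. In these cases
\eqref{main2} is therefore optimal up to the value of $c$. In the rest of the
range, optimality would follow from the conjectured existence of a profile, which
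we do not prove. The lower bounds themselves are unconditional.

\medskip
{\it 3. The endpoints}: The statement fails for $s_c=0$ by conservation of mass.
It also fails for $s_c=1$, $N=3$, where blow up with bounded $\dot H^1$ norm
occurs, see \cite{K} and the references therein.

\medskip
Section 2 collects three estimates on averages of the mass density. Section 3
contains the virial inequality, which is the main part of the work. The two
theorems are derived in Section 4, and Appendix A recalls the construction of
Yang's multiplier. Unless otherwise stated, $C$ and $c$ depend only on $N$ and
$p$. For matrices, $|A|$ is the operator norm, $\sym A=\frac12(A+A^T)$ and
$A:B=\tr(AB^T)$.

\section{Estimates on Poisson averages}

Let $P_r(z)=c_Nr(r^2+|z|^2)^{-\frac{N+1}2}$ be the Poisson kernel. We write
$f_r=P_rf=P_r*f$, with $P_0$ the identity. Recall that $P_rP_{r'}=P_{r+r'}$ and
that $f_r(x)$ is harmonic in $(x,r)$. Let $f\geq0$ be a nonzero function in some
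Lebesgue space. The formula for the kernel shows that $r^Nf_r$ is nondecreasing in
$r$, that $f_r/r$ is nonincreasing in $r$, and that
\begin{equation}\label{harn}
f_r(x+z)\leq\Big(1+\frac{|z|}r\Big)^{N+1}f_r(x),\qquad
r^m|\nabla^m_{x,r}\log f_r|\leq C_m\quad(m\geq1).
\end{equation}
For $0\leq\ell\leq r$ we have
$\int_{B(y,r)}f_\ell\leq Cr^Nf_{r+\ell}(y)\leq Cr^Nf_r(y)$. Hence by Fubini, for
any $F\geq0$,
\begin{equation}\label{fub}
\int Ff_\ell\,dx\leq C\int\Big(\sup_{B(y,r)}F\Big)f_r(y)\,dy,\qquad 0\leq\ell\leq r.
\end{equation}

From now on $\rho,j,K$ are the densities associated with $v$. For $\delta>0$,
define the concentration set
\begin{equation}\label{bad}
\B_\delta=\Big\{x\in\R^N:\ \int_{B(x,r)}\rho>\delta r^{2s_c}\ \mbox{ for some }0<r\leq1\Big\}.
\end{equation}

\begin{Lemma}[Interpolation away from the concentration set]\label{interp}
Let $v\in\dot H^{s_c}\cap\dot H^1$. Then
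\begin{equation}\label{good}
\int_{\R^N\setminus\B_\delta}|v|^{p+1}\leq
C\delta^{\frac{p-1}2}|\nabla v|_{L^2}^2+C\int\rho_1^{\frac{p+1}2}.
\end{equation}
If $|\nabla v|_{L^2}=1$, then also
\begin{equation}\label{gn}
\int|v|^{p+1}\leq C|\rho_1|_{L^\infty}^{\frac{(1-s_c)(p-1)}2}+C\int\rho_1^{\frac{p+1}2}.
\end{equation}
\end{Lemma}

\head{Proof of Lemma \ref{interp}}

We argue as in \cite{H}. Let $F$ be the Hardy--Littlewood maximal function of
$|\nabla v|$. For almost every $x$ and all $r>0$,
$$|v(x)|\leq CrF(x)+C\Big(r^{-N}\int_{B(x,r)}\rho\Big)^{\frac12}.$$
If $x\notin\B_\delta$ and $r\leq1$, the last term is at most
$C\sqrt\delta\,r^{-\frac2{p-1}}$. When $F(x)\geq\sqrt\delta$, choose
$r^{\frac{p+1}{p-1}}=\sqrt\delta/F(x)$. Otherwise choose $r=1$. In both cases
$|v|^{p+1}\leq C\delta^{\frac{p-1}2}F^2+C\rho_1^{\frac{p+1}2}$ at $x$, and
\eqref{good} follows from the maximal theorem. To get \eqref{gn}, sum over a grid
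of unit cubes $\mathcal C$ the Gagliardo--Nirenberg inequality
$$\int_{\mathcal C}|v|^{p+1}\leq
C|v|_{L^2(\mathcal C)}^{(1-s_c)(p-1)}|\nabla v|_{L^2(\mathcal C)}^{2+s_c(p-1)}
+C|v|_{L^2(\mathcal C)}^{p+1}.$$
Lemma \ref{interp} is proved.

\medskip
The next lemma expresses the orthogonality of the fluctuations of the velocity at
different scales. It is a weighted form of the classical Littlewood--Paley
argument based on Green's formula \cite[Chapter IV]{S}.

\begin{Lemma}[Square function estimate]\label{square}
Let $0\neq v\in\dot H^{s_c}\cap\dot H^1$ and set
$$U(x,r)=\frac{\nabla\rho_r+ij_r}{\rho_r},\qquad
Q(x,r)=\sum_{m=1}^3r^m|\nabla_{x,r}^mU|,\qquad
\mathcal N(r)^2=\sup_{0<\ell\leq r}\int Q(x,r)^2\rho_\ell\,dx .$$
Then
\begin{equation}\label{sq}
\rho_r|U(\cdot,r)|^2\leq4P_r|\nabla v|^2,\qquad
\int_0^\infty\mathcal N(r)^2\,\frac{dr}r\leq C|\nabla v|_{L^2}^2 .
\end{equation}
\end{Lemma}

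\head{Proof of Lemma \ref{square}}

Since $\rho_rU=P_r(2\bar v\nabla v)$, the first bound is the Cauchy--Schwarz
inequality. In this proof, $\nabla$ and $\Delta$ act in $(x,r)$ on functions
defined in the half space. Both $\rho_r$ and $\rho_rU$ are harmonic, so
\begin{equation}\label{ell}
\Delta U+2(\nabla\log\rho_r\cdot\nabla)U=0,\qquad
\Delta(\rho_r|U|^2)=2\rho_r|\nabla U|^2 .
\end{equation}
Thus $4P_r|\nabla v|^2-\rho_r|U|^2$ is nonnegative and superharmonic, and it
dominates the Green potential of $2\rho_r|\nabla U|^2$. The integral over the
hyperplane of height $R$ of the Green function with pole at height $r$ equals
$\min(r,R)$. Integrating over this hyperplane and letting $R\to+\infty$, we get
\begin{equation}\label{lp}
2\int_0^\infty\!\!\int r\rho_r|\nabla U|^2\,dx\,dr\leq4|\nabla v|_{L^2}^2 .
\end{equation}
By \eqref{harn}, the coefficients of the first equation in \eqref{ell} satisfy
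scale invariant bounds of all orders. Interior elliptic estimates for $U$ minus
its mean, and the Poincar\'e inequality, give
$$\sup_{B(y,r)}Q(\cdot,r)^2\leq
Cr^{1-N}\int_{r/2}^{2r}\!\int_{B(y,2r)}|\nabla U(x,r')|^2\,dx\,dr' .$$
On this domain of integration, $\rho_r(y)\leq C\rho_{r'}(x)$. So \eqref{fub} yields
$$\mathcal N(r)^2\leq Cr\int_{r/2}^{2r}\!\int\rho_{r'}|\nabla U(x,r')|^2\,dx\,dr' .$$
We integrate against $dr/r$ and use \eqref{lp}. Lemma \ref{square} is proved.

\medskip
For a solution $v$ on $[0,\tau]$ we write $k(t)=|\nabla v(t)|_{L^2}$. Our
smallness assumption at the unit scale is
\begin{equation}\label{small}
|v(0)|_{L^2+L^{p+1}}<\nu,\qquad\int_0^\tau k(t)\,dt\leq\nu .
\end{equation}
Set $d_*=N\frac{p-1}{p+1}$, and note that $d_*>2s_c$ because $p+1>p_c$.

\begin{Lemma}[Transport of mass]\label{transport}
There exists $C_0=C_0(N,p)$ such that under \eqref{small}, at every time
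$t\in[0,\tau]$,
\begin{equation}\label{unit}
|\sqrt{\rho_1}|_{L^\infty}+|\sqrt{\rho_1}|_{L^{p+1}}\leq C\nu,
\end{equation}
and for $0<\ell\leq R\leq1$,
\begin{equation}\label{dense}
\int_{\{R^N\rho_R\geq C_0\nu^2R^{d_*}\}}\rho_\ell\leq\frac{C\nu^2}{R^2}.
\end{equation}
\end{Lemma}

\head{Proof of Lemma \ref{transport}}

Write $v(0)=\phi+\phi'$ with $|\phi|_{L^{p+1}}\leq\nu$ and $|\phi'|_{L^2}\leq\nu$.
From \eqref{laws},
$$|\partial_t\rho_R|\leq\frac CRP_R|j|\leq\frac CR\sqrt{\rho_R}\,(P_R|\nabla v|^2)^{\frac12}.$$
Therefore $\sqrt{\rho_R(t)}\leq f+f'$, where
$$f=(P_R|\phi|^2)^{\frac12},\qquad
f'=(P_R|\phi'|^2)^{\frac12}+\frac CR\int_0^\tau(P_R|\nabla v|^2)^{\frac12}dt .$$
These functions satisfy $|f|_{L^{p+1}}\leq\nu$, $R^Nf^2\leq C\nu^2R^{d_*}$ and
$|f'|_{L^2}\leq C\nu/R$.

Take $R=1$. Averaging over unit balls and using \eqref{harn} gives
$\sqrt{\rho_1}\leq C\nu$. Hence $\sqrt{\rho_1}\leq f+\min(f',C\nu)$, which proves
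\eqref{unit}. For general $R$ and $C_0$ large, \eqref{harn} shows that
$f\leq\frac12\sqrt{\rho_R}$ on the $R$-neighborhood of the set in \eqref{dense}.
On this neighborhood $\rho_R\leq4(f')^2$, and \eqref{dense} follows from
\eqref{fub}. Lemma \ref{transport} is proved.

\section{The main Propositions}

Let $n=1$ if $s_c\leq\frac12$ and $n=2$ if $s_c>\frac12$. Then $n\leq N$,
$n-1<2s_c\leq n$, and
\begin{equation}\label{gap}
(p-1)(N-n+1)>(p-1)(N-2s_c)=4 .
\end{equation}

\begin{Prop}[Virial inequality with an adapted weight]\label{prop1}
Let $0<\delta<\frac12$, and let $\nu>0$ be small enough in terms of $\delta,N,p$.
Let $v$ be a solution on $[0,\tau]$ which satisfies \eqref{small} and $k\geq1$.
Then there is an absolutely continuous function $G$ on $[0,\tau]$ such that
\begin{equation}\label{size}
|G|\leq\delta\nu k
\end{equation}
and, almost everywhere,
\begin{equation}\label{virial}
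G'\leq(4+C\delta)k^2-\gamma_p(N-n+1)\int_{\B_\delta}|v|^{p+1}+C\delta\int|v|^{p+1}.
\end{equation}
\end{Prop}

\head{Proof of Proposition \ref{prop1} for $s_c\neq\frac12$}

Here $2s_c<n$. Fix $L=L(\delta)\geq1$ such that
\begin{equation}\label{defL}
\binom Nn\delta^{-n}e^{1-(n-2s_c)L/2}\leq\delta^n .
\end{equation}
Three small parameters $\kappa,\e,\nu$ are then chosen, in this order. The
constants implicit in $\lesssim$ depend only on $N,p,L$.

By H\"older, $\int_{B(x,r)}\rho\leq Cr^{d_*}|v|_{L^{p+1}}^2$. Since $d_*>2s_c$,
there is an integer $S\geq1$ such that, for all $t\in[0,\tau]$, only radii
$r\geq e^{-S}$ can occur in \eqref{bad}. No estimate will depend on $S$. We
parametrize the scales by
$$r=e^{-\sigma},\qquad\sigma\in[0,S].$$
The objects below are functions of $(t,x,\sigma)$, of class $\mathcal C^1$ in $t$
by \eqref{laws} and smooth in $x$.

\step{1}{A weight on the scales.}

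Define
$$g=\log\rho_r,\qquad D=N+r\partial_rg,\qquad W=(r^{N-2s_c}\rho_r)^\kappa,\qquad
Z=1+\int_0^\sigma W\,d\sigma',\qquad\omega=\frac{LW}{Z^2}.$$
Here $0\leq D\leq N+1$. One may think of $D$ as the dimension of the measure
$\rho\,dx$ seen from $x$ at scale $r$. We have
$\partial_\sigma W=\kappa(2s_c-D)W\leq2\kappa\,\partial_\sigma Z$. By \eqref{unit},
$W|_{\sigma=0}\leq\kappa^2$ for $\nu$ small. Hence
\begin{equation}\label{om1}
W\leq2\kappa Z,\qquad\omega\leq2L\kappa,\qquad
\int_0^S\omega\,d\sigma=L\Big(1-\frac1{Z(S)}\Big)\leq L .
\end{equation}
If $x\in\B_\delta$, then $W\geq(c\delta)^\kappa\geq\frac12$ at some
$\sigma\in[0,S]$, so that $Z(S)\geq\frac1{4\kappa}\geq2$. Thus
\begin{equation}\label{om2}
\int_0^S\omega\,d\sigma\geq\frac L2\qquad\mbox{on }\B_\delta .
\end{equation}
Next, $\partial_\sigma\omega=\big(\kappa(2s_c-D)-2W/Z\big)\omega$. This gives
\begin{equation}\label{om3}
|\partial_\sigma\omega|\lesssim\kappa\omega,\qquad
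\int_0^S\omega(2s_c-D)\,d\sigma\geq\frac1\kappa\int_0^S\partial_\sigma\omega\,d\sigma
\geq-L\kappa .
\end{equation}
Finally, \eqref{harn} gives $r|\nabla W|+r^2|\nabla^2W|\lesssim\kappa W$ and
$W(x+z)\leq(1+|z|/r)^{(N+1)\kappa}W(x)$. The same bounds hold for $Z$, which
involves only scales larger than $r$. For $\kappa$ small, we obtain
\begin{equation}\label{om4}
r|\nabla\omega|+r^2|\nabla^2\omega|\lesssim\kappa\omega,\qquad
\omega(x+z)\leq(1+|z|/r)^{\frac14}\omega(x).
\end{equation}

\step{2}{A matrix logistic equation.}

Let $H=-r^2\nabla^2g$, which is bounded by \eqref{harn}. We claim that for every
symmetric matrix $\Pi$ with $0\leq\Pi\leq I$ and $\tr\Pi=n$,
\begin{equation}\label{trace}
\Pi:H\geq(N+1-n)(n-D)-\partial_\sigma D .
\end{equation}
Proof of \eqref{trace}: Put $m=N+1$, $\varphi(z)=(1+|z|^2/r^2)^{-m/2}$ and
$\zeta=|z|^2/(r^2+|z|^2)$, so that $r^N\rho_r=c_N\varphi*\rho$. Let
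$\langle\cdot\rangle$ denote the average for the measure $\varphi(z)\rho(x-z)dz$.
From $r\partial_r\varphi=m\zeta\varphi$ and $r\partial_r\zeta=-2\zeta(1-\zeta)$,
$$D=m\langle\zeta\rangle,\qquad m(m+2)\langle\zeta^2\rangle=r\partial_rD+D^2+2D .$$
Moreover,
$$-r^2\nabla^2\varphi=m(1-\zeta)\Big(I-(m+2)\zeta\,\frac{z\otimes z}{|z|^2}\Big)\varphi .$$
Since $H\geq-r^2\nabla^2\rho_r/\rho_r$ as symmetric matrices, we find
$$\Pi:H\geq m\big\langle(1-\zeta)(n-(m+2)\zeta)\big\rangle=(m-D)(n-D)+r\partial_rD .$$
Now \eqref{trace} follows from $(m-D)(n-D)=(m-n)(n-D)+(n-D)^2$.

\medskip
For each $(t,x)$, let the symmetric matrix $A(\sigma)$ solve
\begin{equation}\label{ode}
\partial_\sigma A=\omega\,\sym\big(A(I-A)H\big),\qquad A(0)=\delta I .
\end{equation}
As long as $0<A<I$, the quantities
$\partial_\sigma\log\det A=\omega\tr((I-A)H)$ and
$\partial_\sigma\log\det(I-A)=-\omega\tr(AH)$ are bounded. So $A$ exists on
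$[0,S]$ and $0<A<I$. We claim:
\begin{equation}\label{trA}
\tr A(S)\geq(N-n+1)(1-\delta)\qquad\mbox{on }\B_\delta .
\end{equation}
Proof of \eqref{trA}: Let $y_1,\dots,y_N>0$ be the eigenvalues of $Y=A^{-1}-I$.
Let $\Sigma$ be their $n$-th elementary symmetric function, which is the sum of
the principal $n\times n$ minors of $Y$. At a given $\sigma$, use an orthonormal
basis in which $A(\sigma)$ is diagonal. Then \eqref{ode} gives
$(\partial_\sigma Y)_{ii}=-\omega y_iH_{ii}$, and the off-diagonal entries of
$\partial_\sigma Y$ do not contribute to $\partial_\sigma\Sigma$. Hence
$$\partial_\sigma\log\Sigma=-\omega\sum_i\pi_iH_{ii},\qquad
\pi_i=\frac{y_i}\Sigma\frac{\partial\Sigma}{\partial y_i}\in[0,1],\qquad\sum_i\pi_i=n .$$
We apply \eqref{trace} and write $n-D=(n-2s_c)+(2s_c-D)$. An integration by parts
with \eqref{om1} and \eqref{om3} shows that
$|\int_0^S\omega\,\partial_\sigma D\,d\sigma|\lesssim\kappa$. Using also the second
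bound in \eqref{om3}, we get for $\kappa$ small
$$\log\Sigma(S)\leq\log\Sigma(0)-(n-2s_c)\int_0^S\omega\,d\sigma+1 .$$
On $\B_\delta$, \eqref{defL} and \eqref{om2} now give $\Sigma(S)\leq\delta^n$. So
at most $n-1$ eigenvalues of $Y(S)$ exceed $\delta$, and \eqref{trA} follows.

\medskip
Differentiating \eqref{ode} in $x$ gives
$|\partial_\sigma\nabla^mA|\lesssim\omega|\nabla^mA|+\omega r^{-m}$, first for
$m=1$ and then for $m=2$. By Gronwall's lemma and \eqref{om1},
\begin{equation}\label{dA}
r|\nabla A|+r^2|\nabla^2A|\lesssim\kappa .
\end{equation}

\step{3}{Construction of the vector field.}

Let $d=\frac12(2s_c+d_*)$. Take a smooth $h_0:\R\to[0,1]$ equal to $0$ on
$(-\infty,0]$ and to $1$ on $[1,+\infty)$, and define
$$h=h_0\Big(\log\frac{r^N\rho_r}{\e r^d}\Big),\qquad M=h\,\omega\,A(I-A),\qquad
\alpha=-r^2M\nabla g .$$
We have $r^N\rho_r\leq\rho_1$, and $\rho_1\to0$ as $|x|\to\infty$ uniformly in
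$t\in[0,\tau]$. So $\alpha$ is supported in a fixed compact set.

Let $\omega_0=\kappa e^{-\kappa(d-2s_c)\sigma}$ and $\Omega=\omega+\omega_0$. Then
\begin{equation}\label{Om}
\Omega\lesssim\kappa,\qquad\int_0^S\Omega\,d\sigma\lesssim1,\qquad
\Omega(x+z)\leq(1+|z|/r)^{\frac14}\Omega(x).
\end{equation}
Choose $\e$ such that $L(e\e)^\kappa\leq\kappa^2$. The functions $1-h$, $\nabla h$
and $\nabla^2h$ vanish unless $r^N\rho_r\leq e\e r^d$, and in that region
$\omega\leq LW\leq\kappa\omega_0$. Together with \eqref{om4} and \eqref{dA}, this gives
\begin{equation}\label{dM}
|M|\leq\Omega,\qquad
|M-\omega A(I-A)|+r|\nabla M|+r^2|\nabla^2M|\lesssim\kappa\Omega .
\end{equation}
Using \eqref{harn} and \eqref{ode}, we deduce
\begin{equation}\label{dal}
r^{-1}|\alpha|+|\nabla\alpha|+r|\nabla^2\alpha|\lesssim\Omega,\qquad
|\sym\nabla\alpha-\partial_\sigma A|\lesssim\kappa\Omega .
\end{equation}
By \eqref{Om} and \eqref{dal},
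$|\nabla\alpha(x+z)-\nabla\alpha(x)|\lesssim(|z|/r)^{1/2}\Omega(x)$ for all $z$.
Since $\int P_\ell(z)|z|^{1/2}dz=C\ell^{1/2}$, it follows that
\begin{equation}\label{smooth}
|P_\ell\nabla\alpha-\nabla\alpha|\lesssim\sqrt\kappa\,\Omega,\qquad
P_\ell\Omega\lesssim\Omega\qquad\mbox{for }0\leq\ell\leq\kappa r .
\end{equation}

For $1\leq i\leq S$, let $\ell_i=\kappa e^{-i}$ and
$\alpha^i=\int_{i-1}^i\alpha\,d\sigma$. In the rest of this proof,
$\ell=\ell(\sigma)$ stands for $\ell_i$ when $i-1<\sigma\leq i$, so that
$\kappa r/e\leq\ell\leq\kappa r$. We define
$$a=\sum_{i=1}^SP_{\ell_i}\alpha^i,\qquad
G=\int a\cdot j\,dx=\int_0^S\!\!\int\alpha\cdot j_\ell\,dx\,d\sigma .$$
Let $1\leq m\leq S$ and $0\leq\ell_i'\leq\ell_i$. For $\kappa$ small, \eqref{Om},
\eqref{dal} and \eqref{smooth} give
$$\Big|\sum_{i=1}^m\sym P_{\ell'_i}\nabla\alpha^i-\big(A(m)-\delta I\big)\Big|\leq\delta .$$
With $0<A<I$ and \eqref{trA}, we conclude that
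\begin{equation}\label{key}
\sum_{i=1}^m\sym P_{\ell_i-\ell_m}\nabla\alpha^i\leq I,\qquad
\dv a\geq(N-n+1)\mathbf 1_{\B_\delta}-3N\delta .
\end{equation}

\step{4}{Proof of \eqref{size}.}

Let $R=r^{d/d_*}\in[r,1]$. Where $\alpha\neq0$, we have
$R^N\rho_R\geq r^N\rho_r\geq\e R^{d_*}$. We take $C_0\nu^2\leq\e$, so that
\eqref{dense} gives $\int_{\{\alpha\neq0\}}\rho_\ell\leq C\nu^2/R^2$. Also
$|\alpha|\lesssim\kappa r$, and $\int|j_\ell|^2/\rho_\ell\leq4k^2$ by \eqref{sq}.
By Cauchy--Schwarz and $d<d_*$,
$$|G|\lesssim\kappa\nu k\int_0^\infty e^{-(1-d/d_*)\sigma}d\sigma\lesssim\kappa\nu k .$$
This gives \eqref{size} for $\kappa$ small.

\step{5}{The derivative of $G$ and its kinetic part.}

Let $\xi=j_\ell/\rho_\ell=\im U(x,\ell)$. We apply $P_\ell$ to the second law in
\eqref{laws} and integrate against $\alpha$. Adding and subtracting
$\nabla\alpha:(j_\ell\otimes j_\ell)/\rho_\ell$, we get
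\begin{equation}\label{Gprime}
G'=G_1+G_2-\gamma_p\int\dv a\,|v|^{p+1},
\end{equation}
where
\begin{align*}
G_1&=\sum_{i=1}^S\int\nabla\alpha^i:\mathcal R_i\,dx,\qquad
\mathcal R_i=P_{\ell_i}K-\frac{j_{\ell_i}\otimes j_{\ell_i}}{\rho_{\ell_i}},\\
G_2&=\int_0^S\!\!\int\Big[\big(\partial_t\alpha+(\xi\cdot\nabla)\alpha\big)\cdot j_\ell
+\nabla\dv\alpha\cdot\nabla\rho_\ell\Big]dx\,d\sigma .
\end{align*}
Put $\mathcal D_S=\mathcal R_S$ and, for $i<S$,
$$\mathcal D_i=\mathcal R_i-P_{\ell_i-\ell_{i+1}}\mathcal R_{i+1}
=P_{\ell_i-\ell_{i+1}}\Big(\frac{j_{\ell_{i+1}}\otimes j_{\ell_{i+1}}}{\rho_{\ell_{i+1}}}\Big)
-\frac{j_{\ell_i}\otimes j_{\ell_i}}{\rho_{\ell_i}} .$$
All these symmetric matrices are nonnegative, by Cauchy--Schwarz and the pointwise
bound $j\otimes j\leq\rho K$. Moreover
$\mathcal R_i=\sum_{m\geq i}P_{\ell_i-\ell_m}\mathcal D_m$. So \eqref{key} gives
\begin{equation}\label{G1}
G_1=\sum_{m=1}^S\int\mathcal D_m:\sum_{i=1}^mP_{\ell_i-\ell_m}\nabla\alpha^i
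\leq\sum_{m=1}^S\int\tr\mathcal D_m=\int\tr\mathcal R_1\leq4k^2 .
\end{equation}

\step{6}{Control of $G_2$.}

With the notation of Lemma \ref{square}, let
$$\tilde Q=Q(x,r)+\int_\ell^1\min\Big(1,\frac r{r'}\Big)Q(x,r')\frac{dr'}{r'} .$$
We claim the pointwise bound
\begin{equation}\label{mat}
|\partial_t\alpha+(\xi\cdot\nabla)\alpha|+|\nabla^2\alpha|\lesssim
\Omega\,\big(\tilde Q+\kappa|U(x,\ell)|\big).
\end{equation}
Proof of \eqref{mat}: For $r'\geq\ell$ we have
\begin{equation}\label{vert}
|U(x,r')-U(x,\ell)|\leq\int_\ell^{r'}Q(x,r'')\frac{dr''}{r''}.
\end{equation}
Since $\nabla g=\re U$, \eqref{dM} gives
$|\nabla^2\alpha|\lesssim\Omega\,(Q(x,r)+\kappa|U(x,r)|)$. By \eqref{vert}, this
is the required bound on $\nabla^2\alpha$.

For the first term, fix $(t,x,\sigma)$ and freeze $\xi$ and $\ell$ at their values
there. The operator $\T=\partial_t+\xi\cdot\nabla$ then has constant coefficients.
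At any scale $r'=e^{-\sigma'}$ with $\sigma'\leq\sigma$, the conservation of mass
reads
$$\T g=-\dv\im U-(\im U-\xi)\cdot\nabla g .$$
We differentiate this identity up to twice in space and evaluate it at $(t,x)$.
By \eqref{harn} and \eqref{vert},
\begin{equation}\label{calE}
\cE(\sigma'):=\sum_{m=0}^2(r')^m|\T\nabla^mg(\sigma')|\lesssim
\frac1{r'}\Big(Q(x,r')+\int_\ell^{r'}Q(x,r'')\frac{dr''}{r''}\Big).
\end{equation}
Let $\cE^*(\sigma')=\cE(\sigma')+\int_0^{\sigma'}\cE$. We now follow $\T$ through
the construction. First, $|\T W|\leq W\cE$ and $|\T h|\lesssim\cE$. As $W\leq Z$
and $Z$ is increasing, $|\T Z|\leq Z\int_0^{\sigma'}\cE$. Hence
$|\T\omega|\lesssim\omega\cE^*$. From \eqref{ode},
$$|\partial_{\sigma'}\T A|\lesssim\omega|\T A|+\omega\cE^*,$$
so that $|\T A|\lesssim\int_0^{\sigma'}\omega\cE^*\lesssim\int_0^{\sigma'}\cE$ by
Gronwall's lemma and \eqref{om1}. Altogether,
$$|\T\alpha(\sigma)|\lesssim\omega\,r\,\cE^*(\sigma).$$
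Finally $r\cE^*(\sigma)\lesssim\tilde Q$ by \eqref{calE} and Fubini, which proves
\eqref{mat}.

\medskip
We now integrate. By \eqref{sq}, \eqref{smooth} and \eqref{Om},
\begin{equation}\label{I1}
\int_0^S\!\!\int\Omega\,|U(x,\ell)|^2\rho_\ell\,dx\,d\sigma\leq
4\int|\nabla v|^2\Big(\int_0^SP_\ell\Omega\,d\sigma\Big)dx\lesssim k^2 .
\end{equation}
By Minkowski's inequality,
$$\Big(\int\tilde Q^2\rho_\ell\,dx\Big)^{\frac12}\leq
\mathcal N(r)+\int_{\kappa r/e}^\infty\min\Big(1,\frac r{r'}\Big)\mathcal N(r')\frac{dr'}{r'} .$$
The last integral is a convolution for the measure $dr/r$, with a kernel of mass
$2+|\log\kappa|$. Young's inequality, \eqref{sq} and $\Omega\lesssim\kappa$ give
\begin{equation}\label{I2}
\int_0^S\!\!\int\Omega\,\tilde Q^2\rho_\ell\,dx\,d\sigma\lesssim\kappa|\log\kappa|^2k^2 .
\end{equation}
Both $|j_\ell|$ and $|\nabla\rho_\ell|$ are at most $|U(x,\ell)|\rho_\ell$. So
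\eqref{mat}, \eqref{I1}, \eqref{I2} and Cauchy--Schwarz yield
$|G_2|\lesssim\sqrt\kappa\,|\log\kappa|\,k^2$. Thus $|G_2|\leq\delta k^2$ for
$\kappa$ small. Inserting this bound, \eqref{G1} and \eqref{key} into
\eqref{Gprime} proves \eqref{virial}. Proposition \ref{prop1} is proved for
$s_c\neq\frac12$.

\medskip
For $s_c=\frac12$ we need the following multiplier. It is due to Yang
\cite[Section 2]{Y}, see also \cite[Section 2]{LY}. The form stated here is proved
in Appendix A. Norms and scalar products in one variable are taken on $(-2,2)$.

\begin{Lemma}[Yang's multiplier]\label{yang}
Let $0<\theta_0<\theta_1$ with $L=\log(\theta_1/\theta_0)\geq1$. Consider the
nonnegative functions $\mu\in H^1(\R)$ supported in $[-1,1]$ with
$\int\mu\leq\theta_0$, and write $F(z)=\int_{-\infty}^z\mu$. There is a map
$\mu\mapsto b\in H^2(-2,2)$ such that:

(i) $0\leq b\leq\theta_0^{-1}\int\mu$ and $0\leq b'\leq1$. Moreover $b'(z)=1$ if
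$\int_{z-r}^{z+r}\mu\geq4\theta_1r$ for some $r>0$.

(ii) $|b|_{H^2}\leq C\theta_0^{-1}|\mu|_{H^1}$ and
$\int|b''|^2\mu\leq CL^{-2}\int_{\{\mu>0\}}|\mu'|^2/\mu$.

(iii) For two such densities,
$\theta_0|b-\tilde b|_{L^2}^2\leq\langle b-\tilde b,F-\tilde F\rangle$.
\end{Lemma}

\head{Proof of Proposition \ref{prop1} for $s_c=\frac12$}

Now $n=1$, $N\geq2$ and $p+1\leq6$. We take $\theta_1=\delta^3/16$,
$\theta_0=e^{-1/\delta}\theta_1$, and then $\nu$ small.

\step{1}{Localization.}

Choose $0\leq\psi\in\mathcal C_c^\infty((-1,1)^N)$ such that the translates
$\psi_y=\psi(\cdot-y)$, $y\in\mathbf Z^N$, satisfy $\sum\psi_y^2=1$. Let $m_y$ and
$k_y$ be the $L^2$ norms of $v$ and $\nabla v$ on the cube $y+(-1,1)^N$. On this
cube $m_y^2\leq C\rho_1$. So \eqref{unit} and $p+1\leq6$ give
\begin{equation}\label{sums}
\sum k_y^2\leq Ck^2,\qquad\sum m_y^6\leq C\nu^6,\qquad\sum m_y^3k_y\leq C\nu^3k .
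\end{equation}
Fix $y$ and a coordinate direction $e_i$. Write $z=x_i-y_i$, let $x'$ be the other
coordinates, and set
$$\mu(z)=\int\psi_y^2\rho\,dx',\qquad w(z)=\int\psi_y^2\,j\cdot e_i\,dx' .$$
By the Sobolev inequality in $z$, the $L^2(dx')$ norm of $v$ on each slice of the
cube is at most $C(m_y+k_y)$. With Cauchy--Schwarz, this gives
\begin{equation}\label{marg}
|\mu|_{H^1}+|w|_{L^2}+\int_{\{\mu>0\}}\frac{|\mu'|^2}\mu\leq C(m_y+k_y)^2 .
\end{equation}
Likewise, $w$ is continuous in time with values in $L^2$. Since
$\int\mu\leq m_y^2\leq C\nu^2\leq\theta_0$, Lemma \ref{yang} provides a function
$b=b_{y,i}(t,z)$. We define
$$G_{y,i}=\langle b,w\rangle,\qquad G=\sum_{y,i}G_{y,i}.$$
Then $|G_{y,i}|\leq2\theta_0^{-1}m_y^3k_y$, and \eqref{size} follows from
\eqref{sums} for $\nu$ small.

\step{2}{The derivative of $G_{y,i}$.}

By \eqref{laws}, $\partial_tF=-w+f$, where
$f(z)=\int_{\{x_i-y_i<z\}}\nabla(\psi_y^2)\cdot j$ satisfies $|f|\leq Cm_yk_y$.
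By (iii), $b$ is Lipschitz in time with values in $L^2$, and
$\theta_0|\partial_tb|_{L^2}^2\leq\langle\partial_tb,\partial_tF\rangle$ for almost
every $t$. Therefore
\begin{equation}\label{dtb}
\langle\partial_tb,w\rangle\leq-\theta_0|\partial_tb|_{L^2}^2+\langle\partial_tb,f\rangle
\leq C\theta_0^{-1}\nu^2k_y^2 .
\end{equation}
The second law in \eqref{laws} and the bound on slices show that $w$ is
$\mathcal C^1$ in time with values in the dual of $H^2(-2,2)$, with
$$\langle b,\partial_tw\rangle=\int\nabla(\psi_y^2b)\cdot Ke_i
+\int\nabla\partial_i(\psi_y^2b)\cdot\nabla\rho
-\gamma_p\int\partial_i(\psi_y^2b)|v|^{p+1}.$$
As $b$ is bounded in $H^2$, the function $G_{y,i}$ is Lipschitz, and
$G_{y,i}'=\langle\partial_tb,w\rangle+\langle b,\partial_tw\rangle$ almost everywhere.

By (i), the first integral above is at most
$4\int\psi_y^2|\partial_iv|^2+C\theta_0^{-1}\nu^2k_y^2$. The second one is bounded
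in absolute value by
$$Ck_y\Big[\Big(\int|b''|^2\mu\Big)^{\frac12}+|b|_{H^1}(m_y+k_y)\Big].$$
If $k_y\geq m_y$, we use the second bound in (ii), \eqref{marg}, and
$|b|_{H^1}^2\leq C\theta_0^{-1}\nu^2$, which follows from (i). The expression is
then at most $C(\delta+\theta_0^{-1/2}\nu)k_y^2$. If $k_y<m_y$, then
$\mu\leq Cm_y^2$ and $|b|_{H^2}\leq C\theta_0^{-1}m_y^2$, so it is at most
$C\theta_0^{-1}m_y^3k_y$. For $\nu$ small, we have shown
\begin{equation}\label{Gyi}
G_{y,i}'\leq4\int\psi_y^2|\partial_iv|^2-\gamma_p\int\partial_i(\psi_y^2b)|v|^{p+1}
+C\delta k_y^2+C\theta_0^{-1}m_y^3k_y .
\end{equation}

\step{3}{Summation.}

The bound on slices also gives $|w|_{L^2}\leq C(m_y+k_y)k_y$, hence
$|\langle\partial_tb,w\rangle|\leq C\theta_0^{-1}k^2k_y^2$. With the estimates of
step 2, this shows that $\sum|G'_{y,i}|$ is bounded on $[0,\tau]$. So $G$ is
Lipschitz and we may sum \eqref{Gyi}. By \eqref{sums} and $k\geq1$,
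$$G'\leq(4+C\delta)k^2-\gamma_p\int\Big(\sum_{y,i}\psi_y^2b_{y,i}'-\delta\Big)|v|^{p+1}.$$
The sum in parentheses is nonnegative. Let $x\in\B_\delta$, with $r$ as in
\eqref{bad}. Then $\delta r\leq C\nu^2$ by \eqref{unit}. If $\psi_y(x)\geq\delta$,
then $\psi_y\geq\delta/2$ on $B(x,r)$ for $\nu$ small. In each direction we thus
have $\int_{z-r}^{z+r}\mu\geq\delta^3r/4=4\theta_1r$, and $b'_{y,i}=1$ at $x$ by
(i). Hence $\sum_{y,i}\psi_y^2b'_{y,i}\geq N(1-2^N\delta^2)$ on $\B_\delta$. This
gives \eqref{virial} and completes the proof of Proposition \ref{prop1}.

\medskip
We now bring in the energy and eliminate $G$.

\begin{Prop}[Two point inequality]\label{prop2}
There exist $\delta_0,\nu\in(0,\frac14)$, depending only on $N$ and $p$, with the
following property. Let $v$ be a solution on $[0,\tau]$ which satisfies
\eqref{energy}, \eqref{small} and $k(0)\geq1$. Then $k\geq1$ on $[0,\tau]$, and for
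$0\leq t_1\leq t_2\leq\tau$,
\begin{equation}\label{two}
\int_{t_1}^{t_2}k^2\,dt\leq2^{-8}\nu\,\big(k(t_1)+k(t_2)\big).
\end{equation}
\end{Prop}

\head{Proof of Proposition \ref{prop2}}

By \eqref{energy},
\begin{equation}\label{pot}
\gamma_p\int|v|^{p+1}=(p-1)\big(k^2-2E(v)\big)\geq(p-1)(1-2\delta_0)k^2 .
\end{equation}
If $k(t)=1$ at some time, this contradicts \eqref{gn} and \eqref{unit} for $\nu$
small. By continuity, $k>1$ on $[0,\tau]$.

We apply Proposition \ref{prop1} with $\nu\leq\delta$. By \eqref{good} and
\eqref{unit},
$$G'\leq\big(4+C\delta+C\delta^{\frac{p-1}2}\big)k^2-(N-n+1-C\delta)\,\gamma_p\int|v|^{p+1}.$$
In view of \eqref{gap} and \eqref{pot}, there are $\delta_0,c_0>0$ depending only
on $N,p$ such that $G'\leq-c_0k^2$ for all small $\delta$. We fix such a $\delta$
with $\delta\leq2^{-8}c_0$, and then $\nu$. Integrating from $t_1$ to $t_2$ and
using \eqref{size} gives \eqref{two}. Proposition \ref{prop2} is proved.

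\section{Proof of the main theorems}

\subsection{Proof of Theorem \ref{thm1}}

Let $\delta_0,\nu$ be given by Proposition \ref{prop2}. By scaling we may assume
that $k(0)=1$. As in \cite{MR}, the logarithm comes from counting the scales at
which $v(0)$ is not small. Here the threshold $\nu$ does not depend on the critical
norm, which is why the exponent is sharp.

\step{1}{Counting the bad scales.}

For integers $i\geq0$, let
$$R_i=2^{\frac i{1+s_c}},\qquad v^{(i)}(t,x)=R_i^{\frac2{p-1}}v(R_i^2t,R_ix).$$
Call $i$ \emph{good} if $|v^{(i)}(0)|_{L^2+L^{p+1}}<\nu$, and let $J$ be the number
of indices which are not good. Let $\mathcal K$ be the $K$-functional of the couple
$(L^2,L^{p+1})$, and define $\vartheta\in(0,1)$ by
$\frac1{p_c}=\frac{1-\vartheta}2+\frac\vartheta{p+1}$. A change of variables gives
$$|v^{(i)}(0)|_{L^2+L^{p+1}}=\lambda_i^{-\vartheta}\,\mathcal K(\lambda_i,v(0)),\qquad
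\lambda_i=R_i^{d_*/2}.$$
The sequence $\lambda_i$ is geometric, and $(L^2,L^{p+1})_{\vartheta,q}=L^{p_c,q}$,
see \cite[Sections 3.1 and 5.3]{BL}. Therefore
\begin{equation}\label{count}
\nu^qJ\leq\sum_i\big(\lambda_i^{-\vartheta}\mathcal K(\lambda_i,v(0))\big)^q
\leq C(N,p,q)\,|v(0)|_{L^{p_c,q}}^q .
\end{equation}
Set $B=2^{J+1}$. For every $y\geq1$, there is a good $i$ with $y\leq2^i\leq By$.

\step{2}{Change of the time variable.}

Let $y(t)=\nu^{-1}\int_0^tk$ and $y_*=y(\tau)$. If $i$ is good, Proposition
\ref{prop2} applies to $v^{(i)}$ on the rescaled image of the interval where
$y(t)\leq R_i^{1+s_c}=2^i$. Taking $i$ large shows that $k>0$ on $[0,\tau]$, so we
may regard $k$ as a continuous function of $y\in[0,y_*]$. Scaling back, we obtain
for every good $i$ and all $0\leq y_1\leq y_2\leq\min(2^i,y_*)$:
\begin{equation}\label{inY}
k(y_1)\geq R_i^{s_c-1}\geq2^{-i},\qquad
\int_{y_1}^{y_2}k\,dy\leq2^{i-8}\big(k(y_1)+k(y_2)\big).
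\end{equation}

\step{3}{A monotone quantity.}

Define the nondecreasing function
$$\Psi(y)=\max_{0\leq y_1\leq y}\frac1{k(y_1)^2}\int_{y_1}^yk .$$
We first note that
\begin{equation}\label{Psi1}
\Psi(y)\geq\frac{y-y_1}{2k(y_1)}\qquad\mbox{for }0\leq y_1<y\leq y_* .
\end{equation}
Indeed, $f(z)=\int_z^yk$ satisfies $f\leq\Psi(y)(f')^2$, that is
$-(\sqrt f)'\geq1/(2\sqrt{\Psi(y)})$ on $[0,y)$. Hence
$(y-y_1)/(2\sqrt{\Psi(y)})\leq\sqrt{f(y_1)}\leq\sqrt{\Psi(y)}\,k(y_1)$.

We claim that for every good $i\geq1$ with $2^i\leq y_*$,
\begin{equation}\label{Psi2}
\Psi(2^i)\geq2^5\,\Psi(2^{i-1}).
\end{equation}
Proof of \eqref{Psi2}: Let $y_1$ attain the maximum defining $\Psi(2^{i-1})$, and
let $\Gamma(y)=\int_{y_1}^yk$. Suppose first that
$\Gamma(2^{i-1})\geq2^{i-7}k(y_1)$. Then \eqref{inY} gives
$\Gamma\leq\frac12\Gamma+2^{i-8}\Gamma'$ on $[2^{i-1},2^i]$. So
$\Gamma(2^i)\geq e^{64}\Gamma(2^{i-1})$, which implies \eqref{Psi2}. In the
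opposite case $\Psi(2^{i-1})<2^{i-7}/k(y_1)$, while
$\Psi(2^i)\geq2^{i-2}/k(y_1)$ by \eqref{Psi1}. So \eqref{Psi2} holds again.

\step{4}{Conclusion.}

Let $1\leq y\leq y_*$. We have $\Psi(1)\geq\frac12$ by \eqref{Psi1}. Since $\Psi$
is nondecreasing and at most $J$ indices are not good, \eqref{Psi2} gives
$$\Psi(y)\geq\tfrac12(y/B)^5 .$$
On the other hand, apply \eqref{inY} with a good $i$ such that $y\leq2^i\leq By$.
We get $k\geq1/(By)$ on $[0,y]$, and then
$$\Psi(y)\leq(By)^2+(By)^3k(y)\leq2(By)^3k(y).$$
Hence $k(y)\geq y^2/(4B^8)$. For $y\leq\min(1,y_*)$, \eqref{inY} gives
$k(y)\geq1/B$. Therefore
$$\tau=\nu\int_0^{y_*}\frac{dy}{k(y)}\leq B+4B^8\leq5\cdot2^{8(J+1)},$$
and \eqref{life} follows from \eqref{count}.

If $E(u_0)\leq0$, then \eqref{energy} holds on every interval of existence, both
for $u(t)$ and for $\bar u(-t)$. So both life spans are finite, and Theorem
\ref{thm1} is proved.

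\subsection{Proof of Theorem \ref{thm2}}

By \eqref{scal}, there is $t_0<T$ such that
$E(u_0)\leq\delta_0|\nabla u(t)|_{L^2}^2$ on $[t_0,T)$. For $t_0<t<T$, we apply
Theorem \ref{thm1} to the solution $v(t')=\bar u(t-t')$ on $[0,t-t_0]$. Together
with \eqref{scal}, this gives for $t$ near $T$
$$c(u_0)^{\frac2{1-s_c}}\,\frac{t-t_0}{T-t}\leq(t-t_0)|\nabla u(t)|_{L^2}^{\frac2{1-s_c}}
\leq C\exp\left(C|u(t)|_{L^{p_c,q}}^q\right),$$
with $C=C(N,p,q)$. Taking logarithms, we find
$C|u(t)|_{L^{p_c,q}}^q\geq\frac12|\log(T-t)|$ for $t$ close enough to $T$. This is
\eqref{main}. The choice $q=p_c$ gives the first bound in \eqref{main2}. The choice
$q=2$ and the embedding $\dot H^{s_c}\subset L^{p_c,2}$ give the second. Theorem
\ref{thm2} is proved.

\section*{Appendix A: The one dimensional multiplier}

We prove Lemma \ref{yang}. The construction, a slope constrained projection
followed by a logarithmic average, is that of \cite{Y}.

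\step{1}{A single level.}

For $\theta\in[\theta_0,\theta_1]$, let
$\Phi(z)=\frac{z^2}2-\theta^{-1}\int_{-\infty}^zF$, so that $\Phi''=1-\mu/\theta$.
Let $\hat\Phi$ be the convex envelope of $\Phi$, and let $V=\Phi-\hat\Phi\geq0$. On
each component $(z_1,z_2)$ of $\{V>0\}$, the function $\hat\Phi$ is affine and
tangent to $\Phi$ at both ends. So $\int_{z_1}^{z_2}\mu=\theta(z_2-z_1)$. Such a
component thus meets $[-1,1]$ and has length at most $1$, and $V$ is supported in
$[-2,2]$. The derivative $\hat\Phi'$ equals $\Phi'$ on $\{V=0\}$ and is constant
on the closure of each component, so it is Lipschitz.

Call \emph{tent} a continuous function $\Lambda\geq0$ of integral $1$ which is
supported in an interval $[-a_1,a_2]$, $a_1,a_2>0$, and is affine on $[-a_1,0]$ and
on $[0,a_2]$. Put
$$\mu_\Lambda(z)=\int\Lambda(z')\mu(z+z')\,dz',\qquad\mu^*=\sup_\Lambda\mu_\Lambda\geq\mu .$$
The difference at $z$ between $\Phi$ and its chord over $[z-a_1,z+a_2]$ is a
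positive multiple of $\mu_\Lambda(z)-\theta$. Hence $\{V>0\}=\{\mu^*>\theta\}$.

Define $b_\theta=z-\hat\Phi'=F/\theta+V'$. Almost everywhere,
$$b_\theta'=1\ \mbox{ on }\{\mu^*>\theta\},\qquad
b'_\theta=\mu/\theta\in[0,1]\ \mbox{ on }\{\mu^*\leq\theta\}.$$
As $b_\theta=F/\theta$ outside $(-2,2)$, we have
$0\leq b_\theta\leq\theta^{-1}\int\mu$. For two densities,
$$\langle b_\theta-\tilde b_\theta,V'-\tilde V'\rangle
=-\int\big[(1-\tilde b'_\theta)V+(1-b_\theta')\tilde V\big]\leq0 .$$
In other words,
$\theta|b_\theta-\tilde b_\theta|_{L^2}^2\leq\langle b_\theta-\tilde b_\theta,F-\tilde F\rangle$.

\step{2}{The average.}

Let $b=L^{-1}\int_{\theta_0}^{\theta_1}b_\theta\,d\theta/\theta$. The bounds on $b$
and $b'$ in (i) are clear, and (iii) follows from Jensen's inequality. With
$\Theta=\min(\theta_1,\max(\theta_0,\mu^*))$, we compute
\begin{equation}\label{bprime}
Lb'=\log\frac\Theta{\theta_0}+\frac\mu\Theta-\frac\mu{\theta_1}.
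\end{equation}

Let $\mathcal M$ and $\mathcal M_\mu$ be the uncentered maximal operators for the
measures $dz$ and $\mu\,dz$. On the line, they are bounded on $L^2(dz)$ and
$L^2(\mu\,dz)$ respectively, with absolute constants. A tent is a superposition of
indicators of intervals containing $0$, and $\mu'=0$ almost everywhere on
$\{\mu=0\}$. So $|\mu_\Lambda'|\leq\mathcal M\mu'$ and
$|\mu_\Lambda'|\leq\mu_\Lambda\,\mathcal M_\mu(\mu'/\mu)$. We truncate
$\mu_\Lambda$ to $[\theta_0,\theta_1]$, take the logarithm, and then the supremum
over $\Lambda$. This shows that $\log\Theta$ is absolutely continuous, with
$$|(\log\Theta)'|\leq\min\big(\theta_0^{-1}\mathcal M\mu',\ \mathcal M_\mu(\mu'/\mu)\big).$$
By \eqref{bprime}, $b''=0$ almost everywhere on $\{\Theta=\theta_1\}$. Elsewhere
$\Theta\geq\max(\mu,\theta_0)$ and
$$L|b''|\leq|(\log\Theta)'|+\frac{|\mu'|}\Theta .$$
The two maximal inequalities, together with the bound on $b$ in (i), now give (ii).

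Finally, both sides of \eqref{bprime} are continuous, so this identity holds
everywhere. The symmetric tent on $[-2r,2r]$ shows that
$\mu^*(z)\geq\frac1{4r}\int_{z-r}^{z+r}\mu$. If the right hand side is at least
$\theta_1$, then $\Theta(z)=\theta_1$ and $b'(z)=1$. This is the last assertion in
(i), and Lemma \ref{yang} is proved.

\begin{thebibliography}{99}

\bibitem{BMR} Y. Bahri, Y. Martel, P. Rapha\"el, Self-similar blow-up profiles for
slightly supercritical nonlinear Schr\"odinger equations, arXiv:1911.11457.

\bibitem{BL} J. Bergh, J. L\"ofstr\"om, {\it Interpolation spaces. An
introduction}, Springer, 1976.

\bibitem{Bo} G. Bouchitt\'e, Optimization of light structures: the vanishing mass
conjecture, arXiv:2001.02022.

\bibitem{C} T. Cazenave, {\it Semilinear Schr\"odinger equations}, Courant Lecture
Notes 10, AMS, 2003.

\bibitem{CW} T. Cazenave, F. Weissler, The Cauchy problem for the critical
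nonlinear Schr\"odinger equation in $H^s$, Nonlinear Anal. 14 (1990), 807--836.

\bibitem{DR} G. De Philippis, F. Rindler, On the structure of $\mathcal A$-free
measures and applications, Ann. of Math. 184 (2016), 1017--1039.

\bibitem{DS} R. Donninger, B. Sch\"orkhuber, Self-similar blowup for the cubic
Schr\"odinger equation, arXiv:2406.16597.

\bibitem{DWZ} D. Du, Y. Wu, K. Zhang, On blow-up criterion for the nonlinear
Schr\"odinger equation, Discrete Contin. Dyn. Syst. 36 (2016), 3639--3650.

\bibitem{GR} L. Gennaioli, F. Rindler, Concentration phenomena and the Vanishing
Mass Conjecture, arXiv:2608.20899.

\bibitem{GV} J. Ginibre, G. Velo, On a class of nonlinear Schr\"odinger equations.
I. The Cauchy problem, general case, J. Funct. Anal. 32 (1979), 1--32.

\bibitem{G} R. Glassey, On the blowing up of solutions to the Cauchy problem for
nonlinear Schr\"odinger equations, J. Math. Phys. 18 (1977), 1794--1797.

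\bibitem{H} L. I. Hedberg, On certain convolution inequalities, Proc. Amer. Math.
Soc. 36 (1972), 505--510.

\bibitem{HR} J. Holmer, S. Roudenko, Divergence of infinite-variance nonradial
solutions to the 3D NLS equation, Comm. Partial Differential Equations 35 (2010),
878--905.

\bibitem{K} T. Kim, Smooth radial quantized Type II blow-up for the
three-dimensional energy-critical nonlinear Schr\"odinger equation,
arXiv:2610.26127.

\bibitem{Li} Z. Li, On stability of self-similar blowup for mass supercritical
NLS, arXiv:2304.02078.

\bibitem{LY} B. Liu, B. Yang, Finite-time blowup for focusing nonlinear
Schr\"odinger equations with $0<s_c\leq1/2$, arXiv:2612.14554.

\bibitem{MR} F. Merle, P. Rapha\"el, Blow up of the critical norm for some radial
$L^2$ super critical nonlinear Schr\"odinger equations, Amer. J. Math. 130 (2008),
945--978; arXiv:math/0605378.

\bibitem{MRS} F. Merle, P. Rapha\"el, J. Szeftel, Stable self-similar blow-up
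dynamics for slightly $L^2$ super-critical NLS equations, Geom. Funct. Anal. 20
(2010), 1028--1071.

\bibitem{OT} T. Ogawa, Y. Tsutsumi, Blow-up of $H^1$ solution for the nonlinear
Schr\"odinger equation, J. Differential Equations 92 (1991), 317--330.

\bibitem{S} E. M. Stein, {\it Singular integrals and differentiability properties
of functions}, Princeton University Press, 1970.

\bibitem{Y} B. Yang, Finite-time blowup for the 3D focusing cubic nonlinear
Schr\"odinger equation, arXiv:2611.40675.

\end{thebibliography}

\end{document}
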